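\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\cX{{\mathcal{X}}}
\newcommand\db{\bar\partial_b}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\dv{\operatorname{div}}

\begin{document}
\title[Positive mass theorem for CR manifolds]{Positive mass theorem
for strictly pseudoconvex CR manifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the positive mass theorem, with rigidity, for asymptotically
flat strictly pseudoconvex CR manifolds of dimension at least five.
The manifold is not assumed to be spin or spherical. As a
consequence, the CR Yamabe functional attains its infimum on every
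closed strictly pseudoconvex CR manifold of dimension at least five.
The proof rests on a Lichnerowicz inequality for the Dirac operator
transverse to the Reeb flow, twisted by the canonical bundle.
\end{abstract}
\maketitle

\section*{Introduction}
Let $M$ be a closed connected strictly pseudoconvex CR manifold of
dimension $2n+1$ with a contact form $\theta$. Denote by $\Delta_b$
the sub-Laplacian and by $W$ the Tanaka--Webster scalar curvature.
The CR Yamabe constant of $M$ is
\[
Y(M)=\inf_{v\neq0}\frac{\int_M v\,(b\Delta_b+W)v\,dV}
{\left(\int_M|v|^b\,dV\right)^{2/b}},\qquad b=2+\frac2n.
\]
Jerison and Lee \cite{JL87} proved that the infimum is attained if
$Y(M)<Y(S^{2n+1})$. In \cite{JL89} they established this inequality
when $n\geq2$ and $M$ is not spherical, that is, not locally
equivalent to the sphere. For spherical $M$, Gamara and Yacoub
\cite{GY} found critical points of the functional, which need not be
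minimizers. As in Schoen's solution of the Riemannian problem
\cite{Sch}, the strict inequality calls for a positive mass theorem,
with the Heisenberg group in place of Euclidean space.

For $n=1$, Cheng, Malchiodi and Yang \cite{CMY} proved such a theorem
assuming that the CR Paneitz operator is nonnegative. Takeuchi
\cite{Tak} showed that this assumption holds for all embeddable $M$.
Without it the mass can be negative \cite{CMY2}.

For $n\geq2$, the results known to us require the whole manifold to
be spherical. Cheng, Chiu and Yang \cite{CCY} used the developing map
to treat closed spherical manifolds with $n\geq3$, and those with
$n=2$ under an integrability condition on a Green function. Cheng and
Chiu \cite{CC} adapted Witten's argument \cite{Wit} to spherical spin
manifolds with $n=2$. This left open the positive mass theorem for
non-spherical structures in every dimension $2n+1\geq5$, and the
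existence of Yamabe minimizers on non-spin spherical $5$-manifolds.

The aim of this paper is to settle both problems. Our argument resembles a scheme
of Kordyukov \cite{Kor}, which builds on the work of Ma and Marinescu
\cite{MM}. The Lichnerowicz formula for a Dirac operator transverse
to a foliation contains, besides curvature terms, a derivative along
the leaves. It comes from the non-integrability of the horizontal
distribution and has no sign. The idea in \cite{Kor} is to control it
by the corresponding formula for an auxiliary Dirac operator, and so
to obtain a spectral gap. We have to control a leafwise
derivative of the same kind. Our foliation is the Reeb flow, which is
not Riemannian in general. The twisting bundle is the canonical
bundle, so no spin structure is needed. The auxiliary operator is the
Dolbeault operator of a K\"ahler manifold bounded by $M$.

Several other ingredients have precedents. For $n=1$, our main
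inequality amounts to the estimate of Chanillo, Chiu and Yang
\cite{ChCY} combined with Takeuchi's theorem, whose proof also uses a
K\"ahler filling. Our way of extracting the mass generalizes that of
\cite{CMY}. We use Rumin's lift of forms of middle degree \cite{Rum},
and we choose extensions with primitive $\bar\partial$-derivative, as
Berndtsson does in \cite{Ber}.

Section~\ref{s:results} contains the definitions and the statements.
In Section~\ref{s:mass} we deduce the positive mass theorem,
Theorem~\ref{t:mass}, from the Lichnerowicz formula and inequality,
Theorems~\ref{t:formula} and~\ref{t:ineq}. These are proved in
Section~\ref{s:Lich}. Section~\ref{s:Yamabe} treats the Yamabe
problem, Theorem~\ref{t:Yamabe}.

\section{Preliminaries and main results}\label{s:results}
\subsection{The transverse Dirac operator}
All manifolds are connected, all structures are smooth, and $n\geq2$.
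Let $H^{1,0}$ be an integrable strictly pseudoconvex CR structure on
a manifold of dimension $2n+1$. Let $\theta$ be a contact form with
positive Levi form and $T$ its Reeb field. We use the conventions of
\cite{Lee} and sum over repeated indices. Choose a local frame
$Z_\alpha$ of $H^{1,0}$ whose dual coframe satisfies
$d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$. The connection and
torsion forms of the Tanaka--Webster connection satisfy
\begin{gather}
d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha
+\theta\wedge\tau^\alpha,\label{e:str}\\
d\omega_\alpha{}^\beta-\omega_\alpha{}^\gamma\wedge\omega_\gamma{}^\beta
\equiv R_{\alpha\bar\beta\gamma\bar\delta}\,
\theta^\gamma\wedge\theta^{\bar\delta}
+i\theta^{\bar\alpha}\wedge\tau^\beta
-i\tau^{\bar\alpha}\wedge\theta^\beta \pmod\theta.\label{e:curv}
\end{gather}
Here $\tau^\alpha$ is a combination of the $\theta^{\bar\beta}$ with
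symmetric coefficients. The tensor
$R_{\alpha\bar\beta\gamma\bar\delta}$ is symmetric in $\alpha,\gamma$
and in $\beta,\delta$. Its trace is the Ricci tensor
$R_{\alpha\bar\beta}$, and $W=R_{\alpha\bar\alpha}$.

Subscripts $\alpha,\bar\alpha,0$ denote covariant derivatives along
$Z_\alpha,Z_{\bar\alpha},T$. We write $\nabla_b$ for the horizontal
part of a covariant derivative. For a real function $v$, we identify
$\nabla_bv$ with the vector field
$v_\alpha Z_{\bar\alpha}+v_{\bar\alpha}Z_\alpha$, and
$\Delta_bv=-\dv\nabla_bv$. Put
\[
\Theta=\theta^1\wedge\dots\wedge\theta^n,\qquad
dV=\frac{\theta\wedge(d\theta)^n}{n!}
=i^{n^2}\theta\wedge\Theta\wedge\bar\Theta.
\]
With respect to $dV$, the divergence of $U^\alpha Z_\alpha$ is
$U^\alpha{}_{,\alpha}$.

Let $K=\Lambda^n(H^{1,0})^*$. Exterior multiplication by $\theta$
identifies it with the canonical bundle. For a section $s=f\Theta$,
the symbols $f_\alpha,f_{\bar\alpha},f_0$ denote the components of
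$\nabla s$, and we put
\[
\nabla's=f_\alpha\,\theta^\alpha\otimes\Theta,\qquad
\db s=f_{\bar\alpha}\,\theta^{\bar\alpha}\otimes\Theta,\qquad
\Box_b=\db^*\db.
\]
By (\ref{e:curv}),
\begin{equation}\label{e:comm}
f_{\alpha\bar\beta}-f_{\bar\beta\alpha}
=if_0\delta_{\alpha\beta}+R_{\alpha\bar\beta}f.
\end{equation}
The transverse ${\rm Spin}^c$ Dirac operator twisted by $K$ is
$D=\sqrt2(\db+\db^*)$, acting on $K$-valued horizontal $(0,*)$-forms.
In degree zero, the trace of (\ref{e:comm}) gives
\[
D^2=2\Box_b=\nabla_b^*\nabla_b+W+in\nabla_T.
\]
The last term is the leafwise derivative that has to be controlled.

By a $(k,0)$-form we mean a $k$-form built from $\theta$ and the
$\theta^\alpha$. The restriction of an $(n,0)$-form to $H^{1,0}$ is a
section of $K$, called its horizontal part. Let $\iota_\alpha$ denote
contraction with $Z_\alpha$. If
$\beta\equiv h^\alpha\iota_\alpha\Theta\pmod\theta$ is an
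$(n-1,0)$-form, then (\ref{e:str}) gives
\begin{equation}\label{e:exact}
\partial_b\beta:=d\beta|_{H^{1,0}}=h^\alpha{}_{,\alpha}\Theta
=-\db^*(h^\alpha\theta^{\bar\alpha}\otimes\Theta).
\end{equation}
Sections of this form will be called exact. This notion does not
depend on $\theta$.

\subsection{The positive mass theorem}
The Heisenberg group $\HH^n$ is the hypersurface $\im w=|z|^2$ in
$\CC^n\times\CC$, with coordinates $z$ and $t=\re w$ and contact form
\[
\theta_0=\tfrac12dt+\tfrac i2(z_jd\bar z_j-\bar z_jdz_j).
\]
Put $\rho=(|z|^4+t^2)^{1/4}$. A function of $(z,t)$ is said to be
$O(\rho^\mu)$ if each of its derivatives, of order $k$ in $z,\bar z$
and order $l$ in $t$, is bounded by a multiple of $\rho^{\mu-k-2l}$.

We call $(N,\theta)$ \emph{asymptotically flat} if the following
conditions hold for some $\nu>n$.
\begin{enumerate}
\item The complement of a compact set in $N$ is identified, as a CR
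manifold, with a hypersurface
\[
\im w=|z|^2+F(z,t),\quad \rho>\rho_0,\qquad F=O(\rho^{2-\nu}),
\]
and the function $\rho$ is proper, that is, it extends to a positive
smooth exhaustion function of $N$.
\item On this end, $\theta=u^{2/n}\,i\bar\partial(|z|^2+F-\im w)$
with $u=1+O(\rho^{-\nu})$.
\item $W$ is integrable.
\end{enumerate}
The coordinates $(z,w)$ are fixed as part of the data. We also fix a
smooth function $\chi$, supported in the end and equal to $1$ near
infinity. Put
\[
e=\partial_b(\chi z_1\,dz_2\wedge\dots\wedge dz_n).
\]
Near infinity, $e$ is the horizontal part of
$dz_1\wedge\dots\wedge dz_n$.

After the dilation $(z,t)\mapsto(z/r,t/r^2)$, the structure
$r^{-2}\theta$ on $\{r\leq\rho\leq2r\}$ differs from that of $\HH^n$
by at most $C_kr^{-\nu}$ in each $C^k$ norm. Hence
\begin{equation}\label{e:decay}
\big||e|-1\big|\leq C\rho^{-\nu},\qquad
|\nabla_be|\leq C\rho^{-1-\nu},\qquad
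|\nabla_b\rho|+|T\rho|\leq C.
\end{equation}
The volume of $\{\rho\leq r\}$ grows like $r^{2n+2}$, so
$\nabla_be\in L^2$. The last estimate shows that the Webster metric,
which is the sum of $\theta^2$ and the Levi metric, is complete.

For a section $s=f\Theta$, consider the complex vector field
\[
X(s)=\bar ff_\alpha Z_{\bar\alpha}-(n+1)\bar ff_{\bar\alpha}Z_\alpha.
\]
The \emph{mass} of $N$ is the outward flux
\[
m=\lim_{r\to\infty}\re\int_{\{\rho=r\}}X(e)\lrcorner\,dV.
\]
The limit exists by (\ref{e:div}) below.

\begin{ex}\label{ex:conf}
Suppose that $F=0$, so that $\theta=u^{2/n}\theta_0$ on the end.
Write $e=f\Theta$. Near infinity $|f|=u^{-1}$ and
$\theta\wedge e=\frac12u^{2/n}dw\wedge dz_1\wedge\dots\wedge dz_n$.
Taking the exterior derivative, we find
$f_{\bar\alpha}=\frac2nu^{-1}u_{\bar\alpha}f$. Therefore
\[
\bar ff_{\bar\alpha}=\tfrac2nu^{-3}u_{\bar\alpha},\qquad
\bar ff_\alpha=Z_\alpha|f|^2-f\overline{f_{\bar\alpha}}
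=-bu^{-3}u_\alpha,
\]
and $X(e)=-bu^{-3}\nabla_bu$. If
$u=1+A\rho^{-2n}+O(\rho^{-2n-1})$, then $m=c_nA$ with $c_n>0$. So on
such ends $m$ agrees, up to a positive factor, with the mass studied
in \cite{CCY,CC}.
\end{ex}

\begin{thm}\label{t:mass}
Let $(N,\theta)$ be an asymptotically flat strictly pseudoconvex CR
manifold of dimension $2n+1\geq5$ with $W\geq0$. Then $m\geq0$. If
$m=0$, then $(N,\theta)$ is isomorphic to $(\HH^n,\theta_0)$.
\end{thm}

\begin{thm}\label{t:Yamabe}
Let $M$ be a closed strictly pseudoconvex CR manifold of dimension
$2n+1\geq5$ which is not CR diffeomorphic to the sphere. Then
$Y(M)<Y(S^{2n+1})$. Consequently, the CR Yamabe functional has a
minimizer on every closed strictly pseudoconvex CR manifold of
dimension at least five.
\end{thm}

\subsection{The Lichnerowicz formula and inequality}
The first statement is local. It expresses the leafwise derivative in
a CR invariant way. Consider the operator
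\[
P=(\nabla')^*\nabla'+W-(n+1)\Box_b
\]
on sections of $K$.

\begin{thm}\label{t:formula}
For every section $s$ of $K$, there is a unique $(n,0)$-form $a(s)$
with horizontal part $s$ such that $\theta\wedge da(s)=0$. It does
not depend on $\theta$, and
\[
\langle Ps,s\rangle\,dV=-n\,i^{n^2+1}\,da(s)\wedge\overline{a(s)}.
\]
\end{thm}

The second statement is global.

\begin{thm}\label{t:ineq}
Let $M$ be a closed strictly pseudoconvex CR manifold of dimension
$2n+1\geq5$. For every contact form and every exact section $s$ of
$K$, we have $\int_M\langle Ps,s\rangle\,dV\leq0$, that is,
\[
\|\nabla's\|^2+\int_MW|s|^2\,dV\leq(n+1)\|\db s\|^2.
\]
In particular, if $W\geq W_0>0$, then the spectrum of $\Box_b$ on $K$
lies in $\{0\}\cup[W_0/(n+1),\infty)$.
\end{thm}

The bound is attained on the sphere, where $W=n(n+1)$ and the first
positive eigenvalue is $n$.

We shall use two known facts several times.

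\smallskip
(F1) A closed strictly pseudoconvex CR manifold of dimension at least
five is the boundary of a strictly pseudoconvex domain $\Omega$ in a
projective manifold $\cX$. See \cite{BdM}, \cite{HL} and
\cite[Theorem 8.1]{Lem}.

\smallskip
(F2) On a complete Riemannian manifold, all powers of a formally
self-adjoint first order operator with bounded symbol are essentially
self-adjoint on $C_c^\infty$. Ellipticity is not required
\cite{Che}.

\section{Proof of the positive mass theorem}\label{s:mass}
Throughout this section we assume Theorems~\ref{t:formula}
and~\ref{t:ineq}.

\subsection{The inequality}
If $F=0$ near infinity, then $N$ is the complement of a point $p$ in
a closed CR manifold $M$. Indeed, the functions $\zeta=-z/w$ and
$\eta=-1/w$ identify a neighborhood of infinity with a punctured
neighborhood of the origin in $\{\im\eta=|\zeta|^2\}$. In this case
the coordinates $z_j=\zeta_j/\eta$ can be approximated by global CR
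functions.

\begin{lem}\label{l:global}
Suppose that $F=0$ near infinity. For every $l$, there are CR
functions $y_1,\dots,y_n$ on $N$ such that $y_j-z_j$ extends to a
neighborhood of $p$ as a $C^l$ function vanishing to order $l$ at
$p$.
\end{lem}

\begin{proof}
Write $M=\partial\Omega\subset\cX$ as in (F1). The Taylor series of a
smooth CR function is the restriction of a formal holomorphic series.
So, for any $k\geq3$, there are holomorphic coordinates
$(\hat\zeta,\hat\eta)$ on $\cX$ near $p$ which agree with
$(\zeta,\eta)$ on $M$ to order $k$ at $p$. Up to terms of order $k$,
the domain $\Omega$ is given by $\im\hat\eta>|\hat\zeta|^2$. Hence,
near $p$, the hypersurface $\{\hat\eta=0\}$ meets $\bar\Omega$ only
at $p$.

Let $\Omega'$ be a sufficiently small strictly pseudoconvex
neighborhood of $\bar\Omega$. Then this local hypersurface defines a
closed divisor $S$ in $\Omega'$, contained in a small neighborhood of
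$p$. The Remmert reduction of $\Omega'$ is a Stein space, and the
reduction map is biholomorphic near $M$. By Cartan's Theorem B, there
is a global section $y_j$ of $\mathcal O(S)$ such that
$\hat\eta y_j-\hat\zeta_j$ vanishes to order $k$ at $p$. It restricts
to a CR function on $N$. On $M$ we have
$|\eta|\geq c\operatorname{dist}(\cdot,p)^2$ near $p$. So
$y_j-\zeta_j/\eta$ has the required properties when $k$ is large.
\end{proof}

We now return to an arbitrary asymptotically flat $N$.

\begin{lem}\label{l:sign}
Let $s=e+\db^*h$, where $h$ is a compactly supported $K$-valued
$(0,1)$-form. Then $\langle Ps,s\rangle$ has compact support, and
$\int_N\langle Ps,s\rangle\,dV\leq0$.
\end{lem}

\begin{proof}
By (\ref{e:exact}), $s=\partial_b\beta$, where the $(n-1,0)$-form
$\beta$ equals $z_1dz_2\wedge\dots\wedge dz_n$ outside a compact set.
There $a(s)=dz_1\wedge\dots\wedge dz_n$ is closed, so
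$\langle Ps,s\rangle=0$ by Theorem~\ref{t:formula}. The integral is
$n$ times
\[
Q(s)=-i^{n^2+1}\int da(s)\wedge\overline{a(s)},
\]
which does not involve $\theta$.

Replace $F$ by $\kappa(\rho/r)F$, where $\kappa\in C_c^\infty(\RR)$
equals $1$ on $[0,1]$. For large $r$, the new hypersurface is still
strictly pseudoconvex, and the $z_j$ are still CR functions. So this
change does not affect $Q(s)$, and we may assume that $F=0$ near
infinity.

Take $y_j$ from Lemma~\ref{l:global} with $l$ large, and put
\[
\beta'=y_1dy_2\wedge\dots\wedge dy_n,\qquad
s'=\partial_b(\beta-\beta').
\]
Since $d\beta'$ is a closed $(n,0)$-form, $a(s)=d\beta'+a(s')$. The
form $d\beta'$ has a pole at $p$ whose order does not depend on $l$.
The form $\beta-\beta'$ extends to $M$, and both its smoothness and
its order of vanishing at $p$ tend to infinity with $l$. By Stokes'
theorem, $\int da(s')\wedge\overline{d\beta'}=0$. Thus $Q(s)=Q(s')$.

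Finally, approximate $\beta-\beta'$ by smooth forms in $C^3(M)$.
Theorems~\ref{t:formula} and~\ref{t:ineq} give $Q(s')\leq0$.
\end{proof}

Since $Ps=\big((n+1)f_{\bar\alpha\alpha}-f_{\alpha\bar\alpha}+Wf\big)\Theta$
for $s=f\Theta$, we have
\begin{equation}\label{e:div}
\dv X(s)=|\nabla's|^2+W|s|^2-(n+1)|\db s|^2-\langle Ps,s\rangle.
\end{equation}
For $s$ as in Lemma~\ref{l:sign}, the right-hand side is integrable,
and $X(s)=X(e)$ near infinity. So the mass exists, and
\begin{equation}\label{e:main}
m\geq\|\nabla's\|^2+\int_NW|s|^2\,dV-(n+1)\|\db s\|^2.
\end{equation}
It remains to make the last term small.

\begin{lem}\label{l:dense}
Let $B$ be a first order operator between Hermitian bundles on $N$
such that $|[B,\phi]|\leq C|\db\phi|$ for every function $\phi$. Let
$\sigma$ be a bounded smooth section with $B\sigma\in L^2$. Then
\[
\inf_{h\in C_c^\infty}\|B(\sigma+B^*h)\|=0.
\]
\end{lem}

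\begin{proof}
We first show that $B\sigma$ lies in the closure of $BC_c^\infty$.
For large $r$, put
\[
\phi_r=1-\chi+\chi\,(1-iw/r)^{-n-1}.
\]
Since $\im w$ is bounded below, these functions are uniformly
bounded. They belong to $L^2$, are CR outside a fixed compact set,
and tend to $1$ locally in $C^1$. Hence $\phi_r\sigma\in L^2$ and
$B(\phi_r\sigma)\to B\sigma$ in $L^2$. Multiplying $\phi_r\sigma$ by
$\kappa(\rho/r')$ and letting $r'\to\infty$, we see from
(\ref{e:decay}) that $B(\phi_r\sigma)$ lies in the closure of
$BC_c^\infty$.

Next, apply (F2) to the operator
$\mathcal D=\left(\begin{smallmatrix}0&B^*\\B&0\end{smallmatrix}\right)$.
If $y\in L^2$ is orthogonal to $BB^*C_c^\infty$, then
$(0,y)\in\ker\mathcal D^2=\ker\mathcal D$. So $y$ is orthogonal to
$BC_c^\infty$. Thus $BB^*C_c^\infty$ and $BC_c^\infty$ have the same
closure.
\end{proof}

Take $B=\db$ and $\sigma=e$. We obtain sections $s_k=e+\db^*h_k$ with
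$\|\db s_k\|\to0$. By (\ref{e:main}),
\begin{equation}\label{e:limit}
m\geq\limsup_{k\to\infty}
\Big(\|\nabla's_k\|^2+\int_NW|s_k|^2\,dV\Big)\geq0.
\end{equation}
This proves the first assertion of Theorem~\ref{t:mass}.

\subsection{The case of equality}
\begin{lem}\label{l:parallel}
Let $\sigma_k$ be smooth sections of a Hermitian bundle with a
unitary connection over $N$. Suppose that each $\sigma_k$ equals a
fixed section $\sigma$ outside a compact set, that $|\sigma|\to1$ at
infinity, and that $\|\nabla_b\sigma_k\|\to0$. Then $\sigma_k$
converges in $L^2_{\rm loc}$ to a smooth section $\sigma_\infty$ with
$\nabla_b\sigma_\infty=0$ and $|\sigma_\infty|=1$.
\end{lem}

\begin{proof}
We begin with the Hardy inequality
\begin{equation}\label{e:Hardy}
\|\rho^{-1}v\|\leq C\|\nabla_bv\|,\qquad v\in C_c^\infty(N).
\end{equation}
Put $U=\chi\rho^{-2}\nabla_b|z|^2$, so that $|U|\leq C\rho^{-1}$. On
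$\HH^n$, the divergence of $\rho^{-2}\nabla_b|z|^2$ is
\[
2n\rho^{-2}-2|z|^4\rho^{-6}\geq(2n-2)\rho^{-2}.
\]
Since $n\geq2$, we have $\dv U\geq\rho^{-2}$ on $N$ outside a compact
set $N_0$. Integrating $v^2\dv U$ by parts, we get
\[
\|\rho^{-1}v\|^2\leq C\|\nabla_bv\|^2+C\int_{N_0}v^2\,dV.
\]
If (\ref{e:Hardy}) failed, there would be a sequence $v_k$ with
$\int_{N_0}v_k^2\,dV=1$ and $\|\nabla_bv_k\|\to0$. By the subelliptic
estimate \cite{Hor67} and Rellich's theorem, a subsequence would
converge in $L^2_{\rm loc}$ to a nonzero function $v$ with
$\nabla_bv=0$ and $\rho^{-1}v\in L^2$. Such a function is constant,
because the contact distribution is bracket generating. This is
impossible, since $\rho^{-1}\notin L^2$.

By Kato's inequality, (\ref{e:Hardy}) also holds for sections. Hence
$\rho^{-1}(\sigma_k-\sigma)$ is a Cauchy sequence in $L^2$. The limit
$\sigma_\infty$ of $\sigma_k$ satisfies $\nabla_b\sigma_\infty=0$, so
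it is smooth \cite{Hor67} and has constant length. This length is
$1$, because $\rho^{-1}(\sigma_\infty-\sigma)\in L^2$.
\end{proof}

Assume now that $m=0$.

\emph{Step 1: the Ricci tensor vanishes.} By (\ref{e:limit}) and
Lemma~\ref{l:parallel}, the sections $s_k$ converge to a horizontally
parallel section of unit length. Fatou's lemma gives $W=0$. By
(\ref{e:comm}), $R_{\alpha\bar\beta}$ is a multiple of
$\delta_{\alpha\beta}$. Hence $R_{\alpha\bar\beta}=0$.

\emph{Step 2: there is a horizontally parallel coframe.} Let $y$ be a
complex function. Since $y_{\alpha\beta}=y_{\beta\alpha}$ and the
Ricci tensor vanishes, the commutation relations
\cite[Lemma 2.3]{Lee} give
\[
y_{\beta\alpha\bar\alpha}-y_{\alpha\bar\alpha\beta}=iy_{\beta0},
\qquad
y_{\beta\alpha\bar\alpha}-y_{\beta\bar\alpha\alpha}=iny_{\beta0}.
\]
Eliminating $y_{\beta0}$, we find that the vector field
\[
U(y)=\overline{y_\beta}\,\big((n-1)y_{\beta\alpha}Z_{\bar\alpha}
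+y_{\beta\bar\alpha}Z_\alpha-ny_{\alpha\bar\alpha}Z_\beta\big)
\]
satisfies
\begin{equation}\label{e:Bochner}
\dv U(y)=(n-1)\sum_{\alpha,\beta}|y_{\beta\alpha}|^2
+\sum_{\alpha,\beta}|y_{\beta\bar\alpha}|^2
-n\Big|\sum_\alpha y_{\alpha\bar\alpha}\Big|^2.
\end{equation}

Suppose that $y^j=z_j$ near infinity for $j=1,\dots,n$. We compute
the flux of $\sum_jU(y^j)$. Near infinity, $e=f\Theta$, where $f$ is
the determinant of the matrix $\Xi=(y^j_\beta)$. As in
(\ref{e:decay}), the matrix $\Xi^*\Xi-1$ has size at most
$C\rho^{-\nu}$, and $|\nabla_b\Xi|\leq C\rho^{-1-\nu}$. Write
$\approx$ for equality up to terms bounded by $C\rho^{-1-2\nu}$. Then
\[
\operatorname{tr}(\Xi^*\nabla_b\Xi)\approx
\operatorname{tr}(\Xi^{-1}\nabla_b\Xi)\approx\bar f\,\nabla_bf,
\]
that is,
\[
\overline{y^j_\beta}\,y^j_{\beta\alpha}\approx\bar ff_\alpha,\qquad
\overline{y^j_\beta}\,y^j_{\beta\bar\alpha}\approx\bar ff_{\bar\alpha}.
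\]
Since $y^j$ is CR near infinity,
$y^j_{\beta\bar\alpha}=iy^j_0\delta_{\alpha\beta}$ there. It follows
that
\[
\overline{y^j_\beta}\,y^j_{\alpha\bar\alpha}
=n\,\overline{y^j_\alpha}\,y^j_{\alpha\bar\beta}
\approx n\bar ff_{\bar\beta}.
\]
Therefore $\sum_jU(y^j)\approx(n-1)X(e)$. The flux of the error
through $\{\rho=r\}$ is at most $Cr^{2n-2\nu}$, which tends to zero.
Since $m=0$, integration of (\ref{e:Bochner}) gives
\begin{equation}\label{e:flat}
\sum_j\|\nabla_b\partial_by^j\|^2\leq
n\sum_j\|\partial_b^*\partial_by^j\|^2,
\end{equation}
where $\partial_by=y_\alpha\theta^\alpha$ and
$\partial_b^*\psi=-\psi_{\alpha,\bar\alpha}$.

Apply Lemma~\ref{l:dense} with $B=\partial_b^*$ and
$\sigma=\partial_b(\chi z_j)$. It provides functions $y^j$ for which
the right-hand side of (\ref{e:flat}) is arbitrarily small. Now apply
Lemma~\ref{l:parallel} to the linear combinations of the
$\partial_by^j$ with constant coefficient vector of unit length. We
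obtain a global unitary coframe $\theta^1,\dots,\theta^n$ which is
horizontally parallel.

\emph{Step 3: $N$ is the Heisenberg group.} In this coframe,
$\omega_\alpha{}^\beta=\Gamma_\alpha{}^\beta\theta$ for some
functions $\Gamma_\alpha{}^\beta$. The left-hand side of
(\ref{e:curv}) is then $\Gamma_\alpha{}^\beta d\theta$ modulo
$\theta$. The part of type $(2,0)$ gives
$\tau^{\bar\alpha}\wedge\theta^\beta=0$ for all $\alpha,\beta$. Since
$n\geq2$, the torsion vanishes. The part of type $(1,1)$ gives
$R_{\alpha\bar\beta}=in\Gamma_\alpha{}^\beta$, so
$\Gamma_\alpha{}^\beta=0$. By (\ref{e:str}),
\[
d\theta^\alpha=0,\qquad d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}.
\]
These are the structure equations of $\HH^n$. They define a local
isomorphism from the universal cover of $N$ to $(\HH^n,\theta_0)$. It
is an isomorphism, because the Webster metric is complete.

For large $r$, the set $\{\rho\geq r\}\subset N$ is simply connected.
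Its preimage in $\HH^n$ is therefore a disjoint union of copies of
it, one for each element of $\pi_1(N)$. Each copy is closed and
noncompact, and has compact boundary. Since $\HH^n$ has only one end,
there is only one copy. So $N$ is simply connected, and
Theorem~\ref{t:mass} is proved.

\section{Proof of the Lichnerowicz formula and inequality}\label{s:Lich}
\subsection{The formula on the CR manifold}
Every $(n,0)$-form with horizontal part $s=f\Theta$ can be written as
\[
a=f\Theta+\theta\wedge g^\alpha\iota_\alpha\Theta.
\]
Using (\ref{e:str}) and the identity
$d\theta\wedge\iota_\alpha\Theta=-i\theta^{\bar\alpha}\wedge\Theta$,
we get
\[
da=(f_{\bar\alpha}-ig^\alpha)\,\theta^{\bar\alpha}\wedge\Theta
+(f_0-g^\alpha{}_{,\alpha})\,\theta\wedge\Theta+\theta\wedge\xi,
\]
where $\xi$ is a horizontal form of type $(n-1,1)$. Hence
$\theta\wedge da=0$ if and only if $g^\alpha=-if_{\bar\alpha}$. This
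proves that $a(s)$ exists and is unique. The condition
$\theta\wedge da=0$ does not change when $\theta$ is rescaled.

The term $\theta\wedge\xi$ does not contribute to $da\wedge\bar a$,
and we obtain
\begin{equation}\label{e:daa}
-i^{n^2+1}da\wedge\bar a=\Big(-if_0\bar f+ig^\alpha{}_{,\alpha}\bar f
+if_{\bar\alpha}\overline{g^\alpha}
+g^\alpha\overline{g^\alpha}\Big)\,dV.
\end{equation}
For $a=a(s)$, the right-hand side is
$(-if_0+f_{\bar\alpha\alpha})\bar f\,dV$. By the trace of
(\ref{e:comm}),
\[
n(-if_0+f_{\bar\alpha\alpha})
=(n+1)f_{\bar\alpha\alpha}-f_{\alpha\bar\alpha}+Wf,
\]
which is the coefficient of $Ps$. This proves
Theorem~\ref{t:formula}.

Now let $M$ be closed, and put
$Q[a]=-i^{n^2+1}\int_Mda\wedge\bar a$. Integrate the second term of
(\ref{e:daa}) by parts and complete the square:
\[
Q[a]=\int_M\Big(-if_0\bar f-|\db s|^2
+\sum_\alpha|g^\alpha+if_{\bar\alpha}|^2\Big)\,dV.
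\]
Thus, for every $(n,0)$-form $a$ with horizontal part $s$,
\begin{equation}\label{e:min}
\frac1n\int_M\langle Ps,s\rangle\,dV=Q[a(s)]\leq Q[a].
\end{equation}

\subsection{The formula on the filling}
Write $M=\partial\Omega\subset\cX$ as in (F1), and fix a K\"ahler
form $\varpi$ on $\cX$. If $r$ is a defining function of $\Omega$,
negative inside, then $\theta$ is a positive multiple of
$i\bar\partial r|_M$, and $dV$ defines the boundary orientation.
Pullback to $M$ identifies the $(k,0)$-forms of $\cX$ at points of
$M$ with the $(k,0)$-forms of $M$.

Let $a$ be a smooth $(n,0)$-form on $\bar\Omega$. By Stokes' theorem,
\[
Q[a|_M]=i^{(n+1)^2}\int_\Omega da\wedge\overline{da}
=i^{(n+1)^2}\int_\Omega\Big(\partial a\wedge\overline{\partial a}
+\bar\partial a\wedge\overline{\bar\partial a}\Big).
\]
Choose a unitary coframe $\epsilon^j$ with
$\varpi=i\epsilon^j\wedge\bar\epsilon^j$, and put
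$E=\epsilon^1\wedge\dots\wedge\epsilon^{n+1}$. The volume form is
$i^{(n+1)^2}E\wedge\bar E$. Write
$\bar\partial a=\phi_{jk}\,\bar\epsilon^k\wedge\iota_jE$. Then
\[
\bar\partial a\wedge\overline{\bar\partial a}
=-\phi_{jk}\overline{\phi_{kj}}\,E\wedge\bar E
\]
and
\[
|\varpi\wedge\bar\partial a|^2=\sum_{j<k}|\phi_{jk}-\phi_{kj}|^2
=|\bar\partial a|^2-\phi_{jk}\overline{\phi_{kj}}.
\]
Therefore, with norms taken in $L^2(\Omega)$,
\begin{equation}\label{e:fill}
Q[a|_M]=\|\partial a\|^2+\|\varpi\wedge\bar\partial a\|^2
-\|\bar\partial a\|^2.
\end{equation}

This is a Lichnerowicz formula, with boundary term, for the Dolbeault
operator of $\Omega$. Indeed, $a\mapsto\Phi=\varpi\wedge a$ is an
isomorphism from $(n,0)$-forms to $(n+1,1)$-forms. If $\vartheta$ is
the formal adjoint of $\bar\partial$, the K\"ahler identities give
\[
\bar\partial\Phi=\varpi\wedge\bar\partial a,\qquad
\vartheta\Phi=i\partial a.
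\]
Moreover, $\Phi$ lies in the domain of the Hilbert space adjoint
$\bar\partial^*$ if and only if $\partial r\wedge a=0$ along $M$.
This means exactly that the horizontal part of $a|_M$ vanishes.

\subsection{Proof of Theorem~\ref{t:ineq}}
Let $s=\partial_b\beta$. Extend $\beta$ to a smooth $(n-1,0)$-form
$\tilde\beta$ on $\bar\Omega$, and put $a_0=\partial\tilde\beta$.
Then $\partial a_0=0$, and $a_0|_M$ has horizontal part $s$.

Let $\Phi$ be the orthogonal projection of $\varpi\wedge a_0$ onto
$(\ker\bar\partial)^\perp$ in $L^2_{n+1,1}(\Omega)$. Then $\Phi$ lies
in the domains of $\bar\partial$ and $\bar\partial^*$, and
\[
\bar\partial\Phi=\varpi\wedge\bar\partial a_0,\qquad
\bar\partial^*\Phi=0.
\]
By H\"ormander's density lemma \cite{Hor65} (see also
\cite[Lemma 4.3.2]{CS}), $\Phi$ is a limit, in the graph norm of
$\bar\partial\oplus\bar\partial^*$, of forms that are smooth on
$\bar\Omega$ and lie in the domain of $\bar\partial^*$. Write these
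forms as $\varpi\wedge c_k$, and put $a_k=a_0-c_k$. Each $a_k|_M$ has
horizontal part $s$, and
\[
\|\partial a_k\|\to0,\qquad\|\varpi\wedge\bar\partial a_k\|\to0.
\]
Combining (\ref{e:min}) and (\ref{e:fill}), we get
\[
\frac1n\int_M\langle Ps,s\rangle\,dV\leq
\|\partial a_k\|^2+\|\varpi\wedge\bar\partial a_k\|^2\to0.
\]
This proves the inequality.

If $W\geq W_0>0$, take $s=\db^*h$. We obtain
\[
\|\db\db^*h\|^2\geq\frac{W_0}{n+1}\,(\db\db^*h,h)
\]
for all smooth $h$. By (F2), $\db\db^*$ is essentially self-adjoint,
so its spectrum does not meet $(0,W_0/(n+1))$. The operator
$\Box_b=\db^*\db$ has the same nonzero spectrum. This completes the
proof.

\section{The CR Yamabe problem}\label{s:Yamabe}
In this section we prove Theorem~\ref{t:Yamabe}. Put
$Y_0=Y(S^{2n+1})>0$. By \cite{JL89}, we may assume that $M$ is
spherical, and clearly we may assume that $Y(M)>0$.

\subsection{The mass of the Green function}
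Fix $p\in M$ and CR coordinates $(\zeta,\eta)$ which identify a
neighborhood of $p$ with a neighborhood of the origin in $\HH^n$.
Choose a contact form $\theta_M$ that is standard in these
coordinates near $p$. Since $Y(M)>0$, the operator $L=b\Delta_b+W$
has a positive Green function $G$ with pole at $p$. By Folland's
formula for the fundamental solution \cite{Fol} and hypoellipticity,
we can normalize it so that
\[
G=|\eta|^{-n}+G_0,
\]
with $G_0$ smooth near $p$. Put $A=G_0(p)$.

The form $\theta=G^{2/n}\theta_M$ on $N=M\setminus\{p\}$ has $W=0$.
In the coordinates $z=\zeta/\eta$, $w=-1/\eta$, we have
$\theta_0=|\eta|^{-2}\theta_M$ and $|\eta|=\rho^{-2}$. Hence
$\theta=u^{2/n}\theta_0$ on an end $\{\rho>\rho_0\}$, where
\[
u=1+|\eta|^nG_0=1+A\rho^{-2n}+O(\rho^{-2n-1}).
\]
By Theorem~\ref{t:mass} and Example~\ref{ex:conf}, $A\geq0$.

Suppose that $A=0$. Then $N$ is CR diffeomorphic to the sphere with
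one point removed. A CR diffeomorphism between connected open subsets
of the sphere is the restriction of an automorphism \cite{CM}. So the
diffeomorphism extends across $p$, and $M$ is the sphere. As this
case is excluded, $A>0$.

\subsection{The test function}
The following computation is an analogue of Schoen's \cite{Sch}; see
also \cite{CC}. Let $L_0$ and $dV_0$ be the operator $L$ and the
volume form of $(\HH^n,\theta_0)$. For large $\lambda$, consider the
extremal function $v=|1-iw/\lambda|^{-n}$. By \cite{JL88} and
scaling,
\[
L_0v=\mu v^{b-1},\qquad I:=\int_{\HH^n}v^b\,dV_0=c\lambda^{n+1},
\qquad\mu I=Y_0I^{2/b},
\]
where $\mu=c'/\lambda$ and $c,c'>0$. On each compact set, $v-1$ and
its derivatives are bounded by $C/\lambda$.

Choose $\rho_1$ so that $\chi=1$ on $\{\rho\geq\rho_1\}$, and put
\[
\varphi=1+\chi\,(v-1)/u.
\]
Near $p$ we have $G\varphi=\lambda^n|\lambda\eta+i|^{-n}+G_0$. So
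$G\varphi$ is a smooth function on $M$. By the conformal covariance
of $L$, its Yamabe quotient can be computed from $\varphi$ on
$(N,\theta)$. Put
\[
J=\int_{\{\rho\geq\rho_1\}}(u-1)v^{b-1}\,dV_0.
\]
A dilation shows that $J=(c''A+o(1))\lambda$ with $c''>0$.

Outside the support of $\chi$ we have $L\varphi=0$. On the end,
$L_0u=0$ and $u\varphi=u+\chi(v-1)$. The latter equals $v+(u-1)$ for
$\rho\geq\rho_1$. Hence
\[
\int_N\varphi L\varphi\,dV
=\int_{\{\rho>\rho_0\}}u\varphi\,L_0\big(\chi(v-1)\big)\,dV_0
\leq\mu\,(I+J+C).
\]
By convexity,
\[
\int_N|\varphi|^b\,dV\geq\int_{\{\rho\geq\rho_1\}}|v+u-1|^b\,dV_0
\geq I+bJ-C.
\]
Here $C$ does not depend on $\lambda$. Therefore
\[
Y(M)\leq\frac{\mu\,(I+J+C)}{(I+bJ-C)^{2/b}}
=Y_0\Big(1-\frac{c''A}{c}\,\lambda^{-n}+o(\lambda^{-n})\Big),
\]
which is less than $Y_0$ for large $\lambda$. A minimizer now exists
by \cite{JL87}. On the sphere, it exists by \cite{JL88}. This proves
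Theorem~\ref{t:Yamabe}.

\end{document}
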